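# Anderson localization for generic self-similar Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the Laplacian of a finitely ramified self-similar set when the weights of the self-similar measure are generic. For almost every measure, the spectrum on every blow-up is a half-line and is purely singular. On every stationary blow-up it is pure point. This applies to the Sierpinski gasket and to the self-similar Sturm-Liouville operator $\frac{d}{dm}\frac{d}{dx}$ on the half-line. For the latter, all eigenfunctions decay exponentially at an explicit rate. These operators contain no randomness, and no large coupling is needed.

**AMS classification:** 28A80 (34L10, 82B44)

**Key words:** Spectral theory, Anderson localization, Sturm-Liouville operators, analysis on self-similar sets, fractals.

&nbsp;

This text concerns the spectral type of Laplacians on unbounded finitely ramified self-similar sets. On very symmetric sets the spectrum is pure point because compactly supported, or "Neumann-Dirichlet", eigenfunctions are complete (cf [22], [16], [17]). Sabot asked what happens without such eigenfunctions. In [18] he treated $\frac{d}{dm}\frac{d}{dx}$ for a one-parameter family of self-similar measures $m$, and found either continuous spectrum or isolated eigenvalues.

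These works, like the later ones based on a renormalization map (cf [9], [2]), need the cells to rescale the energy by commensurable factors. This fails for almost every self-similar measure. In the generic case the Weyl asymptotics are known ([7], [21]), but to our knowledge the spectral type is not, even on the interval. Results on Anderson localization for fractal graphs assume a random potential (cf [14], [19]).

We prove that generically the fractal itself produces Anderson localization, at all energies. The result covers the Sierpinski gaskets, the polygaskets, the Vicsek set, the Lindstrøm snowflake and the interval. It is obtained for stationary blow-ups, which give the usual unbounded fractals. For the other blow-ups we prove that the spectrum is singular, but we do not decide whether it is pure point.

The proof has three steps.

- Two large adjacent cells have very different impedances at their junction, which acts as a barrier in the sense of Simon and Spencer [20]. So a large cell is nearly opaque unless one of its small subcells resonates.
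- By varying the measure we exclude resonances with all subcells except those of finitely many kinds. Varying the frequency plays this role for Bourgain and Goldstein [3]. Our tool is different: we show that two boundary values of Herglotz functions are essentially independent.
- The remaining resonances occur only at countably many energies. This induction recalls the description of the essential spectrum by limit operators [10].

## 1 Definitions and results

Let $\Psi_1,\dots,\Psi_N$ be contracting similitudes of $\mathbb R^d$, with distinct fixed points $x_1,\dots,x_N$ and connected attractor $X$. Following [17], we fix a boundary $F\subset\{x_1,\dots,x_N\}$, $|F|\ge2$, such that
$$\Psi_i(X)\cap\Psi_j(X)=\Psi_i(F)\cap\Psi_j(F),\qquad i\ne j,$$
and such that $x_i\in F$ lies in no $\Psi_j(X)$ with $j\neq i$. For a word $w$ we put $\Psi_w=\Psi_{w_1}\circ\dots\circ\Psi_{w_n}$, and we write products of weights in the same way. The sets $\Psi_w(X)$ are the cells, and the points of $\Psi_w(F)$ are their vertices. We assume throughout

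(T) $\quad\Psi_i(x)\ne\Psi_j(x)$ for all $x\in F$ and $i\ne j$.

N.B.: (T) holds when the $\Psi_i$ are homotheties with a common ratio, and for the interval below. This covers all the examples named above.

Let $(a,\mathcal D)$ be the form of a regular harmonic structure on $X$ (cf [6], chapter 3; for existence on nested fractals cf [12]). A continuous $f$ is in $\mathcal D$ if and only if all the $f\circ\Psi_i$ are, and
$$a(f)=\sum_i\alpha_i^{-1}a(f\circ\Psi_i),\qquad 0<\alpha_i<1 .$$
For a probability vector $b$ with positive entries, let $m$ be the self-similar measure with weights $b_i$. The embedding $\mathcal D\subset L^2(m)$ is compact, and
$$\sup_X f^2\le C\Big(a(f)+\int f^2dm\Big).\tag{1.1}$$
We set $r_i=\alpha_ib_i$ and define $\rho$ by $\sum r_i^\rho=1$. Hypothesis (H) of [17], [18] says that the $r_i$ are equal. We do not assume it.

For a blow-up $\omega\in\{1,\dots,N\}^{\mathbb N}$ we set
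$$X_{\langle n\rangle}=\Psi_{\omega_1}^{-1}\circ\dots\circ\Psi_{\omega_n}^{-1}(X),\qquad X_{\langle\infty\rangle}=\bigcup_nX_{\langle n\rangle}.$$
We transport to $X_{\langle n\rangle}$ the form $\alpha_{\omega_1}\cdots\alpha_{\omega_n}a$ and the measure $(b_{\omega_1}\cdots b_{\omega_n})^{-1}m$. Their increasing limits are $a_{\langle\infty\rangle}$ and $m_{\langle\infty\rangle}$. Let $H^+_{\langle\infty\rangle}\le0$ be the generator of $a_{\langle\infty\rangle}$, defined on all $L^2$ functions of finite energy.

The blow-up is stationary if $\omega_n$ is eventually equal to some $i$. If moreover $x_i\in F$, then $X_{\langle\infty\rangle}$ has one boundary point, and $H^-_{\langle\infty\rangle}$ is the operator with Dirichlet condition there. In all other cases $H^-_{\langle\infty\rangle}=H^+_{\langle\infty\rangle}$.

We recall the Weyl law.

**Proposition 1.1** ([7], theorem 2.4; [21] for the interval). *Suppose that the $\log r_i$ generate a dense subgroup of $\mathbb R$. Then the number of eigenvalues in $[-s,0]$ of the Dirichlet or Neumann Laplacian on $X$ is asymptotic to $c_0s^\rho$, for some $c_0>0$.*

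Our main result is the following.

**Theorem 1.1** *Fix $X$ and $a$. For Lebesgue almost every $b$, and for both boundary conditions:*

*i) For every blow-up, the spectrum of $H^\pm_{\langle\infty\rangle}$ is $\mathbb R_-$ and has no absolutely continuous part.*

*ii) For every stationary blow-up, the spectrum of $H^\pm_{\langle\infty\rangle}$ is pure point. In particular the eigenvalues are dense in $\mathbb R_-$.*

The operator of [18] corresponds to $X=[0,1]$ and
$$\Psi_1(x)=\alpha x,\qquad \Psi_2(x)=1-(1-\alpha)(1-x),\qquad a(f)=\int (f')^2dx .$$
Here $(\alpha_1,\alpha_2)=(\alpha,1-\alpha)$, and we write $(b_1,b_2)=(b,1-b)$. For $\omega=(1,1,\dots)$ we get $\frac{d}{dm_{\langle\infty\rangle}}\frac{d}{dx}$ on $\mathbb R_+$. By Cauchy-Schwarz, $\rho<\frac12$ when $b\ne\alpha$. Let $\tau(x)$ be the mass of $[0,x]$ for the measure built like $m_{\langle\infty\rangle}$ from the weights $(r_1^\rho,r_2^\rho)$. It is the natural distance to the origin: the number of eigenvalues carried by a large cell is asymptotically proportional to its $\tau$-length.

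**Theorem 1.2** *Fix $\alpha\in(0,1)$. For almost every $b$, the operator $\frac{d}{dm_{\langle\infty\rangle}}\frac{d}{dx}$ on $\mathbb R_+$, with Neumann or Dirichlet condition, has a complete family of eigenfunctions. Every eigenfunction $f$, with eigenvalue $\lambda$, satisfies*
$$\lim_{x\to\infty}\frac{\log\big(|f(x)|+|f'(x)|\big)}{\tau(x)}=-L|\lambda|^\rho,\qquad L=\pi c_0\cot(\pi\rho)>0 .$$

**Remark 1.1:** Some values of $b$ must be removed. For $b=\alpha$ the spectrum is absolutely continuous. For $b=1-\alpha\neq\frac12$ it is continuous for one of the two boundary conditions, by [18]. So the picture found under (H) is exceptional within the family.

**Remark 1.2:** Part ii) includes spaces without boundary. Examples are the Vicsek set blown up at its centre, and the whole line obtained from an interval with three cells and $\omega=(2,2,\dots)$.

## 2 The renormalization equation of the boundary matrix. Opaque cells

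From now on the spectral parameter is $z=-\lambda$. For $x=x_i\in F$ we set
$$\theta_x=\log\alpha_i/\log r_i\in(0,1).$$
These exponents are pairwise distinct for $b$ outside a closed null set. We only consider such $b$, and we fix $\delta>0$ with $|\theta_x-\theta_y|\ge24\delta$ for $x\ne y$. The constants of this section are locally uniform in $b$.

### 2.1 The boundary matrix

Suppose that $z$ is not a Dirichlet eigenvalue of $X$. Each $u\in\mathbb C^F$ has a unique extension $f$ such that
$$a(f,g)-z\int fg\,dm=\langle Q(z)u,g_{|F}\rangle,\qquad\forall g\in\mathcal D .$$
This defines a symmetric matrix $Q(z)$; the bracket is bilinear.

Consider a partition of $X$ into cells $\Psi_w(X)$, with set of vertices $V$. Let $\mathbf Q(z)$ be the matrix on $V$ obtained by adding the matrices $\alpha_w^{-1}Q(r_wz)$, each acting on $\Psi_w(F)$. The following facts come directly from self-similarity, whenever these matrices are defined.

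- Solutions of the eigenvalue equation correspond to solutions of $\mathbf Qu=0$ off the boundary.
- The Green function, restricted to $V$, inverts $\mathbf Q$ once the Dirichlet vertices are removed.
- $Q(z)$ is the Schur complement of $\mathbf Q(z)$ on $F$.

For the partition into $N$ cells, the last fact is the renormalization equation
$$Q(z)=\mathcal T\big(Q(r_1z),\dots,Q(r_Nz)\big),\tag{2.1}$$
where the rational map $\mathcal T$ does not depend on $b$.

With $s=|z|$, we set
$$D_s=\mathrm{diag}(s^{\theta_x/2}),\qquad \hat Q(z)=D_s^{-1}Q(z)D_s^{-1},\qquad P(z)=\sup_{u\neq0}\frac{\|f\|_{L^2(m)}}{\|D_su\|_\infty}.$$
For $Z\subset F$, let $Q_Z$ be the principal submatrix on $Z$. Let $G_Z(v,v';z)$ be the Green function with Neumann condition on $Z$ and Dirichlet condition on $F\setminus Z$. We call $z$ *$\eta$-nonresonant* if
$$|E-z|\ge\eta(E+|z|)$$
for every eigenvalue $E$ of each of these boundary problems. For $0<\eta\le1$, the point $se^{i\eta}$ is always $\eta/3$-nonresonant.

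**Lemma 2.1** *If $|z|\ge\frac13$ and $z$ is $\eta$-nonresonant, then $\|\hat Q(z)\|$, $\|\hat Q_Z(z)^{-1}\|$, $P(z)$ and $|G_Z(v,v;z)|$ are at most $C/\eta$.*

Proof: Take first $z=-s$. Then $\langle Qu,u\rangle$ is the minimum of $a(f)+s\int f^2dm$ over the extensions of $u$.

For $x=x_i\in F$, choose $n\geq1$ with $r_i^ns\asymp1$, so that $\alpha_i^{-n}\asymp s^{\theta_x}$. Inequality (1.1) on the cell $\Psi_i^n(X)$ gives
$$a(f)+s\int f^2dm\ge cs^{\theta_x}f(x)^2.\tag{2.2}$$
Let $h_x$ be harmonic on this cell, equal to 1 at $x$, and null at its other vertices and outside it. Then
$$a(h_x)+s\int h_x^2dm\le Cs^{\theta_x}.\tag{2.3}$$
Hence $c\le\hat Q(-s)\le C$. Also $G_Z(v,v;-s)\le C$ by (1.1).

For general $z$ we use eigenfunction expansions. We have $G_Z(v,v';z)=\sum_j\phi_j(v)\phi_j(v')/(E_j-z)$, and $Q_Z^{-1}$ is the restriction of $G_Z$ to $Z$. Let $h$ be the harmonic extension of $u$, with coefficients $h_j$ in the Dirichlet eigenbasis. Then
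$$f=\sum_j\frac{E_j}{E_j-z}h_j\phi_j,\qquad\langle Q(z)u,u\rangle=a(h)-z\sum_j\frac{E_jh_j^2}{E_j-z}.$$
We conclude by comparing each term with its value at $-|z|$. $\diamondsuit$

### 2.2 Regular and opaque values

Let $s=|z|$, where $z$ is not a Dirichlet eigenvalue. We call $z$

- *regular* if $\|\hat Q(z)\|\le s^\delta$ and $\|\hat Q_Z(z)^{-1}\|\le s^\delta$ for all $Z\subset F$;
- *opaque* if $s^{-\delta}\le|\hat Q_{xx}(z)|\le s^\delta$ and $|\hat Q_{xy}(z)|\le s^{-6\delta}$ for all $x\ne y$ in $F$.

**Lemma 2.2** *Let $|z|$ be large enough.*

*(i) If $z,r_1z,\dots,r_Nz$ are regular, then $z$ is opaque.*

*(ii) If $r_1z,\dots,r_Nz$ are opaque, then $z$ is opaque and $P(z)\le\max_iP(r_iz)$.*

Proof: Let $F_1=\bigcup\Psi_i(F)$. For $v\in F_1$, let $\theta(v)$ be the maximum of $\theta_x$ over the pairs $(i,x)$ with $\Psi_i(x)=v$. By (T) it is attained by a single pair, which we call dominant.

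Divide the row and the column $v$ of $\mathbf Q(z)$ by $s^{\theta(v)/2}$. The Schur complement on $F$ becomes $\hat Q(z)$. The cell $i$ now contributes the entries $\kappa_{i,x}\kappa_{i,y}\hat Q_{xy}(r_iz)$, where

- $\kappa_{i,x}\asymp1$ if $(i,x)$ is dominant;
- $\kappa_{i,x}=O(s^{-12\delta})$ if it is not;
- $\kappa_{i,x_i}=1$ for $x_i\in F$.

(i) Keeping only the dominant pairs gives a block diagonal matrix, with one block for each cell. Its norm is $O(s^\delta)$, and so is the norm of the inverse of its restriction to $F_1\setminus F$. Its Schur complement on $F$ is diagonal, because distinct points of $F$ lie in distinct cells.

The discarded entries are $O(s^{-11\delta})$, so they change the Schur complement by $O(s^{-11\delta+4\delta})$. Thus $\hat Q_{xy}(z)=O(s^{-7\delta})$ for $x\ne y$. The bounds on the diagonal are part of the regularity of $z$.

(ii) Now the off-diagonal entries are $O(s^{-6\delta})$, and the diagonal ones have modulus at least $cs^{-\delta}$. So the restriction to $F_1\setminus F$ is invertible, and for $x=x_i\in F$,
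$$\hat Q_{xy}(z)=\mathbf 1_{x=y}\,\hat Q_{xx}(r_iz)+O(s^{-11\delta}).\tag{2.4}$$
Since $(r_is)^{-\delta}\le|\hat Q_{xx}(r_iz)|\le(r_is)^\delta$ and $r_i<1$, the value $z$ is opaque.

The solution with boundary values $u$ satisfies $s^{\theta(v)/2}|f(v)|\le Cs^{-5\delta}\|D_su\|_\infty$ on $F_1\setminus F$. Hence $\|D_{r_is}(f\circ\Psi_i)_{|F}\|_\infty\le\|D_su\|_\infty$ for every $i$. The bound on $P$ follows from $\|f\|^2=\sum b_i\|f\circ\Psi_i\|^2$. $\diamondsuit$

### 2.3 Solutions on the constant blow-up

Up to scaling and relabelling, every stationary blow-up is $\omega=(1,1,\dots)$. We use this blow-up from now on, except in section 4.2.

The set $X_{\langle j\rangle}$ is obtained from $X_{\langle j-1\rangle}$ by adding the cells $\Psi_1^{-j}\Psi_i(X)$, $i\ge2$. Their matrices are $\alpha_1^j\alpha_i^{-1}Q(r_1^{-j}r_iz)$. Their vertices lie in $W_j\cup W_{j+1}$, where
$$W_j=\Psi_1^{-j}(F_1\setminus F).$$
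We partition $X_{\langle\infty\rangle}$ into these cells for large $j$, together with finitely many other cells. We still write $\mathbf Q$ for the resulting matrix. Put $s_j=r_1^{-j}|z|$ and
$$\varpi(v)=\alpha_1^js_j^{\theta(\Psi_1^jv)}\quad(v\in W_j),\qquad\|u\|_j=\max_{v\in W_j}\varpi(v)^{1/2}|u(v)| .$$

Suppose that $r_1^{-j}r_iz$ is opaque for all $i\ge2$ and $j\ge j_0-1$, and that $s_{j_0}$ is large. The cells meeting at a point of $W_j$ have comparable scales, and exactly one of them is dominant there. So, for $v\in W_j$, $j\ge j_0$, and $v'\ne v$,
$$|\mathbf Q_{vv}|\ge c\,\varpi(v)s_j^{-\delta},\qquad|\mathbf Q_{vv'}|\le C\big(\varpi(v)\varpi(v')\big)^{1/2}s_j^{-6\delta}.\tag{2.5}$$
Moreover $\mathbf Q_{vv'}=0$ unless $v'\in W_{j-1}\cup W_j\cup W_{j+1}$.

**Lemma 2.3** *Under this assumption, let $\mathbf Qu=0$ on $W_j$ for $j_0\le j\le l$. Suppose either that $l<\infty$ and $u=0$ on $W_{l+1}$, or that $l=\infty$ and $\|u\|_j$ grows at most exponentially. Then*
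$$\|u\|_j\le s_j^{-4\delta}\|u\|_{j-1},\qquad j_0\le j\le l .$$

Proof: By (2.5), $\|u\|_j\le s_j^{-4\delta}\max(\|u\|_{j-1},\|u\|_{j+1})$. If the conclusion fails at some index, then $\|u\|_{j+1}\ge s_j^{4\delta}\|u\|_j>0$ from that index on. Both hypotheses exclude this. $\diamondsuit$

Let $G(v,v';z)$ be the kernel of $(-H^\pm_{\langle\infty\rangle}-z)^{-1}$. We write
$$G(v,v';z)=\int\frac{\sigma_{vv'}(dE)}{E-z}.$$
Inequality (1.1) on $X_{\langle j\rangle}$ shows that functions in the form domain are $O(e^{Cj})$ on $X_{\langle j\rangle}$. It also gives
$$G(v,v;-1)\le Ce^{Cj},\qquad v\in X_{\langle j\rangle}.\tag{2.6}$$

## 3 Variation of the measure

We let $b$ move along a segment
$$b(t)=\big(t,(1-t)\beta_2,\dots,(1-t)\beta_N\big).$$
Here $\beta$ is a fixed positive probability vector, and $t$ lies in a compact interval $T\subset(0,1)$ on which the $\theta_x$ are distinct. We also fix a boundary condition, a vertex $o$ of $X_{\langle\infty\rangle}$, and an interval $[E_-,E_+]\subset(0,\infty)$. We write $\sigma_t$ for $\sigma_{oo}$. Constants may depend on all these choices.

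At energy $E$, the cells of $X_{\langle\infty\rangle}$ involve $Q$ at the points
$$s=r_1^{-n}r_wE,\qquad w\in\{2,\dots,N\}^k.\tag{3.1}$$
We only need $n\ge0$, and we call $k$ the *rank* of $s$. Set
$$R_k=k^{(2N+6)/\delta},\qquad\eta_k=R_k^{-5}.$$
This section shows that cells of large rank do not resonate at the energies seen from $o$.

**Proposition 3.1** *For almost every $t\in T$ and $\sigma_t$-almost every $E\in[E_-,E_+]$, there is $k_0$ such that every $s$ of the form (3.1), with $n\geq0$ and $k\ge k_0$, satisfies:*

*(i) if $1\le s\le R_k^2$, then $s$ is $\eta_k$-nonresonant;*

*(ii) if $s\ge R_k^{3/2}$, then $s$ is opaque and $P(s)\le(n+k)^C$.*

### 3.1 Complex weights

**Lemma 3.1** *The matrix $Q_t(z)$ extends holomorphically to $|z|<\epsilon_0$ and $t$ in a complex neighbourhood of $T$. For $\mathrm{Im}\,z\ge0$ it satisfies there*
$$-\mathrm{Im}\,Q_t(z)\ge c\,\mathrm{Im}\,z-C|z|\,|\mathrm{Im}\,t|.\tag{3.2}$$

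Proof: For real $t$, write $Q_t(z)=Q(0)-zM_t+z^2Y_t(z)$. The matrix $M_t$ is the Gram matrix of the harmonic functions, so it is positive definite.

Let $A_i$ be the stochastic matrix giving the values on $\Psi_i(F)$ of a harmonic function. The map $\mathcal T$ is holomorphic near $(Q(0),\dots,Q(0))$, with differential $(Y_i)\mapsto\sum\alpha_i^{-1}A_i^TY_iA_i$. So (2.1) gives
$$M_t=\sum_ib_iA_i^TM_tA_i,\qquad\langle M_t1,1\rangle=1 .$$
The map $M\mapsto\sum b_iA_i^TMA_i$ preserves $\langle M1,1\rangle$. Its powers tend to 0 on $\{\langle M1,1\rangle=0\}$, because harmonic functions are almost constant on small cells. Hence these equations form an invertible linear system, and $M_t$ extends holomorphically.

The rest of (2.1) reads
$$Y(z)=\sum_ib_ir_iA_i^TY(r_iz)A_i+\mathcal R\big(t,z,zY(r_1z),\dots,zY(r_Nz)\big),$$
with $\mathcal R$ holomorphic. Norm matrices as bilinear forms on $\ell^\infty(F)$. The linear part then has norm at most $\sum|b_ir_i|<1$, for $t$ close to $T$. For small $\epsilon_0$, the right-hand side is thus a contraction of a large ball of bounded holomorphic functions of $(t,z)$. For real $t$ the fixed point is $Y_t$, since the equation determines the Taylor coefficients in $z$.

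Finally, (3.2) holds for real $t$ because $M_t>0$, and in general because $\partial_tQ=O(|z|)$. $\diamondsuit$

Given $k$ and a real point $(\xi_0,t_0)$ with $t_0\in T$, consider the domain
$$|\mathrm{Re}\,\xi-\xi_0|<1,\qquad0<\mathrm{Im}\,\xi<1,\qquad|t-t_0|<\frac{10}k,\qquad|\mathrm{Im}\,t|<\frac{10}k\,\mathrm{Im}\,\xi .\tag{3.3}$$
We call $\varphi(\xi,t)$ *admissible at* $(\xi_0,t_0)$ if it is holomorphic there, with $\mathrm{Im}\,\varphi\ge0$ and $|\varphi|\le C/\mathrm{Im}\,\xi$. The constant must not depend on $k,\xi_0,t_0$. The idea of complexifying a parameter inside a cone where positivity survives appears in [1].

Let $G^l$ be the Green function of $X_{\langle l\rangle}$, with Dirichlet condition at its boundary points in $W_{l+1}$ and the chosen condition at $x_1$.

**Lemma 3.2** *For large $k$, the following functions extend to admissible functions.*

*(a) For $e^{\xi_0}\in[E_-,E_+]$ and $l=\lfloor\sqrt k\rfloor$: the function $G^l(o,o;e^\xi)$.*

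*(b) For $1\le e^{\xi_0}\le R_k^2$ and real $u$ with $\|u\|_\infty\le1$: the functions*
$$-\langle Q(e^\xi)D^{-1}u,D^{-1}u\rangle,\qquad\langle Q_Z(e^\xi)^{-1}Du,Du\rangle,\qquad\frac1{|V|}\sum_{v\in V}G_Z(v,v;e^\xi).$$
*Here $D$ is $D_s$ frozen at $(\xi_0,t_0)$. The set $V$ is the vertex set of the partition by the minimal words $w$ with $r_w(t_0)e^{\xi_0}\le\epsilon$, for a small fixed $\epsilon$.*

Proof: In case (a), partition $X_{\langle l\rangle}$ in the same way, using $r_1^{-l}r_w$ in place of $r_w$. For small $\epsilon$, the point $o$ is a vertex of this partition.

In both cases all the words have length $O(\sqrt k)$. So $\mathbf Q$ is a sum, with positive coefficients independent of $t$, of matrices $Q_t(e^{\xi+\mu(t)})$. Each $\mu$ is real for real $t$, and $\mu'=O(\sqrt k)$.

Consider the domain (3.3) with 30 in place of 10. There $|e^{\xi+\mu(t)}|<\epsilon_0$ and $\mathrm{Im}(\xi+\mu(t))=(1+o(1))\,\mathrm{Im}\,\xi$. By (3.2), $\mathrm{Im}\,\mathbf Q$ is negative definite. Hence the principal submatrices of $\mathbf Q$ are invertible, their inverses have positive imaginary part, and their Schur complements have negative imaginary part. This gives holomorphy and the sign.

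For real $t$, the bound $C/\mathrm{Im}\,\xi$ follows from lemma 2.1 in case (b). In case (a) it follows from $G^l(o,o;-1)\le G(o,o;-1)$. For complex $t$, apply the Schwarz lemma on the disc of centre $\mathrm{Re}\,t$ and radius $20\,\mathrm{Im}\,\xi/k$. It gives $|\varphi(\xi,t)|\le3|\varphi(\xi,\mathrm{Re}\,t)|$. $\diamondsuit$

### 3.2 An independence lemma

Fix $n\ge0$ and $w$ of length $k$. In the variables $x=\log E$ and $y=\log s$, relation (3.1) becomes
$$y=x+\gamma(t),\qquad\gamma(t)=-n\log t+k\log(1-t)+\mathrm{const}.$$
We have $|\gamma'|\ge k$ on $T$, and $|\gamma''|\le C|\gamma'|$ near $T$. For large $k$, the function $\gamma$ therefore has a holomorphic inverse on the disc of centre $\gamma(t_0)$ and radius 2, with derivative at most $2/k$.

**Lemma 3.3** *Let $g$ be admissible at $(x_0,t_0)$ and $\varphi$ admissible at $(y_0,t_0)$, where $y_0=x_0+\gamma(t_0)$. For $0<\eta\le\frac14$ and $K>0$,*
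$$\iint_{|x-x_0|,\,|y-y_0|\le1/8}\mathrm{Im}\,g(x+i\eta,t)\;\mathbf 1_{\{|\varphi(y+i\eta,t)|\ge K\}}\;dx\,dt\le\frac CK .$$

Proof: Put $h=\varphi/(K-i\varphi)$. Then $|h|\le|\varphi|/K$ and
$$\mathrm{Im}\,h=\frac{K\,\mathrm{Im}\,\varphi+|\varphi|^2}{K^2+2K\,\mathrm{Im}\,\varphi+|\varphi|^2}\ge\frac12\mathbf 1_{\{|\varphi|\ge K\}}.$$
Use $(x,y)$ as coordinates, so that $t=\gamma^{-1}(y-x)$ and $dx\,dt\le dx\,dy$. Let $\chi\ge0$ be a smooth cut-off equal to 1 on the square and supported in the doubled square. Since $2\,\mathrm{Im}\,g\,\mathrm{Im}\,h=\mathrm{Re}(g\bar h-gh)$, it is enough to bound $\iint\chi gh$ and $\iint\chi g\bar h$.

We integrate the first along the lines $(x+\zeta,y+\zeta)$, on which $t$ is constant. The function $gh$ continues holomorphically to $0\le\mathrm{Im}\,\zeta\le\frac12$.

We integrate the second along the lines $(x+\zeta,y-\zeta)$. On them $t(\zeta)=\gamma^{-1}(y-x-2\zeta)$, so that $|\mathrm{Im}\,t(\zeta)|\le4\,\mathrm{Im}\,\zeta/k$. By (3.3), the function $g\bar h$ continues to the same strip as
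$$g\big(x+\zeta+i\eta,\,t(\zeta)\big)\;\overline{h\big(y-\bar\zeta+i\eta,\,\overline{t(\zeta)}\big)} .$$

Both continuations are bounded by $CK^{-1}(\mathrm{Im}\,\zeta)^{-2}$. So each has a third primitive bounded by $C/K$ up to the real axis. Three integrations by parts finish the proof. $\diamondsuit$

N.B.: This is the mechanism behind the product of distributions with transverse wave front sets (cf [4], section 8.2).

### 3.3 Proof of proposition 3.1

We first compare $G$ with $G^l$, for $l=\lfloor\sqrt k\rfloor$. Let $\eta\in\{\eta_k,\eta_k^2\}$ and $z=e^{x+i\eta}$, with $x$ bounded and $t$ real. By lemmas 2.1 and 2.2 (i), the assumption of lemma 2.3 holds with $j_0=O(\log k)$. Applying that lemma to $G^l(\cdot,o;z)$, and using (2.6), we get $|G^l(v,o;z)|\le e^{-cl^2}$ on $W_l$. By the resolvent identity,
$$|G(o,o;z)-G^l(o,o;z)|=\Big|\sum_{v\in W_l,\,v'\in W_{l+1}}G^l(o,v)\,\mathbf Q_{vv'}\,G(v',o)\Big|\le e^{-ck}.$$
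Hence
$$\sigma_t\big(\{E:|\log E-x|\le\eta/2\}\big)\le C\eta\,\big(\mathrm{Im}\,G^l(o,o;e^{x+i\eta})+e^{-ck}\big).\tag{3.4}$$

Fix $(n,w)$. Consider the pairs $(t,E)\in T\times[E_-,E_+]$ with $1\le s\le R_k^2$. In the coordinates $(x,y)$, cover them by $O(\log k)$ squares of half-side $\frac1{16}$, each centred at such a pair.

On one square, let $\varphi$ be a function of lemma 3.2 (b), where $u$ has entries 0 or 1. Put $K=R_k^{\delta/2}=k^{N+3}$. If $|\varphi(y+i\eta,t)|\ge K$, the Schwarz lemma gives $|\varphi(y'+i\eta,t)|\ge K/3$ for $|y'-y|\le\eta/2$. Average over $y'$, and apply (3.4) and lemma 3.3. The part of the square where $|\varphi(y+i\eta,t)|\ge K$ then has measure $O(k^{-N-3})$ for $\sigma_t(dE)\,dt$.

The condition $s\le R_k^2$ forces $n=O(k)$, and $r_w$ depends only on the number of occurrences of each letter. So each $k$ gives $O(k^N)$ such events. By the Borel-Cantelli lemma, for almost every $(t,E)$ and all large $k$,
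$$|\varphi(\log s+i\eta,t)|<R_k^{\delta/2}\tag{3.5}$$
for all these $s$, $\varphi$ and $\eta$.

(i) Suppose that $s$ is not $\eta_k$-nonresonant. Then one of the boundary problems has an eigenvalue within $3\eta_ks$ of $s$. Let $\phi$ be a normalized eigenfunction, so that $\sup|\phi|\ge1$.

On each cell of the partition defining $V$, the rescaled eigenvalue is $O(\epsilon)$. There $\phi$ is a small perturbation of a harmonic function, so $\max_V|\phi|\ge c$. Also $|V|\le Cs$, because each cell has mass $b_w\ge r_w\ge c/s$. Therefore
$$\mathrm{Im}\,\frac1{|V|}\sum_{v\in V}G_Z(v,v;se^{i\eta_k})\ge\frac c{s^2\eta_k}\ge cR_k .$$
This contradicts (3.5).

(ii) Let $R_k\le s\le R_k^2$. By (i), lemma 2.1 and Cauchy's estimate, each $\varphi$ changes by $O(1)$ between $\log s+i\eta_k^2$ and $\log s$. The matrices $D$ and $D_s$ are comparable on each square. So (3.5) and polarization show that $s$ is regular.

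The number $r_1s$ has rank $k$, and the other $r_is$ have rank $k+1$. If $R_k^{3/2}\le s\le R_k^2$, they are all regular, so $s$ is opaque by lemma 2.2 (i). In this range $P(s)\le C/\eta_k$, by (i) and lemma 2.1.

If $s>R_k^2$, then every $r_is$ is at least $R_{k+1}^{3/2}$. We subdivide until we reach the previous range, which takes $O(n)$ steps, and apply lemma 2.2 (ii) repeatedly. $\diamondsuit$

## 4 The spectral type

### 4.1 The pure point spectrum

Fix $b$. We call $E>0$ *tame* if, for all large $n$, the number $s_n=r_1^{-n}E$ is opaque and $P(s_n)\le e^{Cn}$. In this subsection constants may depend on $E$.

**Lemma 4.1** *Suppose that $r_2E,\dots,r_NE$ are tame.*

*(i) Let $u\neq0$ solve $\mathbf Q(E)u=0$, with the boundary condition $\pm$. If $\|u\|_j$ grows at most exponentially, then $E$ is an eigenvalue of $-H^\pm_{\langle\infty\rangle}$.*

*(ii) If $E$ is an eigenvalue of neither $-H^+_{\langle\infty\rangle}$ nor $-H^-_{\langle\infty\rangle}$, then $E$ is tame.*

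Proof: We use the partition of section 2.3, with the finitely many other cells so small that $E$ lies below their Dirichlet spectrum. Then (2.5) holds for $j\ge j_0$.

(i) By lemma 2.3, $\|u\|_j\le Ce^{-cj^2}$. Let $f$ be the solution extending $u$. On the cells of level $j$, both $P$ and the boundary matrices are $O(e^{Cj})$. So $f$ is in $L^2$ and has finite energy. For $g$ in the form domain,
$$a_{\langle\infty\rangle}(f,g)-E\int fg\,dm_{\langle\infty\rangle}=\sum_{v,v'}g(v)\mathbf Q_{vv'}u(v')=0,$$
the sum being absolutely convergent. Thus $f$ is an eigenfunction.

(ii) Let $\Delta$ be the diagonal matrix equal to $|\mathbf Q_{vv}|$ on $W_j$ for $j\ge j_0$, and to 1 elsewhere. Put $\mathbf M^+=\Delta^{-1/2}\mathbf Q\Delta^{-1/2}$. Let $\mathbf M^-$ be the same matrix with $x_1$ removed if $x_1\in F$.

By (2.5), $\mathbf M^\pm$ is a diagonal matrix of signs plus a compact operator on $\ell^2$. By (i) its kernel is trivial, so it is invertible. Let $\mathbf M_n^\pm$ be its compression to the vertices of $X_{\langle n\rangle}\setminus W_{n+1}$. The compressions of a compact operator converge in norm. Hence the inverses of $\mathbf M_n^\pm$ are uniformly bounded for large $n$.

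We compute the boundary matrix $\alpha_1^nQ(s_n)$ of $X_{\langle n\rangle}$ as a Schur complement, using $(\mathbf M_n^-)^{-1}$.

For $x=x_i\in F$ with $i\neq1$, the boundary point $\Psi_1^{-n}x$ belongs only to the cell $\Psi_1^{-n}\Psi_i(X)$ of $X_{\langle n\rangle}$. Divide its row and column by $(\alpha_1^ns_n^{\theta_x})^{1/2}$. Its diagonal entry becomes $\hat Q_{xx}(r_is_n)$, and its couplings to $\mathbf M_n^-$ are $O(s_n^{-11\delta/2})$. So (2.4) holds at $s_n$ for $x,y\ne x_1$.

Suppose that $x_1\in F$. The entry $\alpha_1^nQ_{x_1x_1}(s_n)=E^{\theta_{x_1}}\hat Q_{x_1x_1}(s_n)$ is bounded. So is its reciprocal, which is the $(x_1,x_1)$ entry of $(\mathbf M_n^+)^{-1}$. Next, apply lemma 2.3 to the solution equal to 1 at $x_1$ and to 0 at the other boundary points. It gives $\hat Q_{x_1y}(s_n)=O(e^{-cn^2})$ for $y\neq x_1$.

Hence $s_n$ is opaque for large $n$. Finally, the values of a solution at all vertices of the partition are at most $e^{Cn}$ times its largest boundary value. With the bound on $P$ in each cell, this gives $P(s_n)\le e^{C'n}$. $\diamondsuit$

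**Proof of theorem 1.1 ii).** Apply proposition 3.1 to countably many $T$, $[E_-,E_+]$ and $o$, and use Fubini's theorem in $\beta$. For almost every $b$, its conclusions then hold for both boundary conditions, every vertex $o$, and $\sigma_{oo}$-almost every $E>0$. Fix such a $b$.

Let $\mathcal E$ be the set of $E$ such that $r_wE$ is an eigenvalue of $-H^+_{\langle\infty\rangle}$ or $-H^-_{\langle\infty\rangle}$ for some word $w$, possibly empty. This set is countable. We claim that it carries each $\sigma_{oo}$ on $(0,\infty)$.

We first construct generalized eigenfunctions. Put
$$u_E(v)=\frac{d\sigma_{vo}}{d\sigma_{oo}}(E),$$
so that $u_E(o)=1$ and $u_E(v)^2\sigma_{oo}\le\sigma_{vv}$. By (2.6) and the Borel-Cantelli lemma, $\|u_E\|_j$ grows at most exponentially for $\sigma_{oo}$-almost every $E$.

For each of our countably many partitions having $o$ as a vertex, $\mathbf Q(z)G(\cdot,o;z)=\mathbf 1_{\{o\}}$. The entries of $\mathbf Q$ are real and analytic off a countable subset of the real line. Stieltjes inversion then gives $\mathbf Q(E)u_E=0$, with the chosen boundary condition, for almost every $E$ at which $\mathbf Q$ is defined.

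Now take such an $E$ outside $\mathcal E$, satisfying proposition 3.1. Then $r_wE$ is tame for every $w\in\{2,\dots,N\}^k$ with $k\ge k_0$. By lemma 4.1 (ii) and descending induction on $k$, the same holds for every $k\ge1$. Lemma 4.1 (i), applied to $u_E$, shows that $E$ is an eigenvalue. This contradicts $E\notin\mathcal E$ and proves the claim.

So every $\sigma_{oo}$ is pure point. The vectors $G(\cdot,o;-1)$ span a dense subspace, because functions in the domain are continuous and the vertices are dense. Hence the spectrum is pure point. $\diamondsuit$

### 4.2 General blow-ups

**Proof of theorem 1.1 i).** Proposition 1.1 applies for almost every $b$. It shows that the number of Dirichlet eigenvalues of $X_{\langle n\rangle}$ in any open subinterval of $\mathbb R_-$ tends to infinity. Imposing the Dirichlet condition on the boundary of $X_{\langle n\rangle}$ changes the resolvent by an operator of rank at most $|F|$. So the spectrum is $\mathbb R_-$.

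It remains to exclude absolutely continuous spectrum when $\omega$ is not stationary. Consider the boundary points of the sets $X_{\langle n\rangle}$, $n\ge n_0$, with $n_0$ large. Each such point $v$ is the image of a point of $F_1\setminus F$ in some $X_{\langle j\rangle}$, and each $j$ accounts for at most $|F|$ of them. We cut at $v$: functions become free on the side of the dominant cell and null on the other sides.

Put $s_j=(r_{\omega_1}\cdots r_{\omega_j})^{-1}$. We pass from one condition at $v$ to the other by adding or subtracting $f(v)$ times the functions $h_x$ of the non-dominant cells. By (2.2) and (2.3), this changes $f$ by $O(s_j^{-12\delta})$ times its form norm.

View both form domains inside the space where all these points are free on every side. Their orthogonal projections differ by an operator of bounded rank and of norm $O(s_j^{-12\delta})$. So do the two resolvents at $z=-1$.

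Making all the cuts in turn thus changes the resolvent by a trace class operator. The resulting operator is a direct sum of operators with compact resolvent. The Kato-Rosenblum theorem ([5], chapter X) concludes the proof. $\diamondsuit$

## 5 Decay of the eigenfunctions on the half-line

We now take $X=[0,1]$ and index $F$ by $1,2$. We fix $b\ne\alpha$ as in section 4.1. We also require that $\vartheta=\log r_2/\log r_1$ satisfy
$$\#\{j\in\mathcal J:\ j\vartheta\in I\bmod1\}\le|\mathcal J|\,|I|+C|\mathcal J|^{1/2}\tag{5.1}$$
for every block $\mathcal J$ of consecutive integers and every interval $I$. This holds for almost every $\vartheta$ ([8], chapter 2), hence for almost every $b$. We set $p_i=r_i^\rho$.

Let $\Gamma(s)$ be the propagator of $\frac{d}{dm}\frac{d}{dx}f=-sf$ on $[0,1]$, acting on $(f,f')$. Let $B(s)$ be its upper right entry. Then $Q_{12}=-1/B$, and the second column of $\Gamma$ is $B\cdot(1,Q_{22})$. Equation (2.1) gives
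$$B(s)=B(r_1s)B(r_2s)J(s),\qquad J(s)=\alpha_2Q_{22}(r_1s)+\alpha_1Q_{11}(r_2s)=\frac{\alpha_1\alpha_2}{G_\emptyset(\alpha,\alpha;s)}.\tag{5.2}$$

The entries of $\Gamma$ are entire functions of order less than 1. Their zeros are the eigenvalues of the four boundary problems, so their counting functions are asymptotic to $c_0s^\rho$. Such functions have completely regular growth, with indicator $\pi c_0\cos\rho(\psi-\pi)/\sin\pi\rho$ in the direction $\psi\in[0,2\pi]$ ([11], chapters I and II). For $\psi=0$ this gives
$$\log\|\Gamma(s)\|\le(L+o(1))s^\rho .\tag{5.3}$$
It also gives $\log|B(s)|\sim Ls^\rho$ outside a set of density zero. The next lemma shows that this lower estimate holds at the energies we need.

**Lemma 5.1** *Let $E$ satisfy the conclusions of proposition 3.1. Fix $k\ge k_0$ and put $s_n=r_1^{-n}r_2^kE$. Then $\log|B(s_n)|\sim Ls_n^\rho$.*

Proof: Let $R=(\log n)^{2/\rho}$. Let $\mathcal W$ be the set of minimal words $w$ with $r_ws_n\le R$. Then $\sum_{\mathcal W}p_w=1$ and $|\mathcal W|\le Cs_n^\rho/(\log n)^2$. Iterating (5.2),
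$$\log|B(s_n)|=\sum_{w\in\mathcal W}\log|B(r_ws_n)|+\sum_{w'}\log|J(r_{w'}s_n)|,\tag{5.4}$$
where $w'$ runs over the $|\mathcal W|-1$ proper prefixes of words of $\mathcal W$.

Each argument $s$ in (5.4) has a rank $k'\in[k_0,Cn]$. If $s\le R_{k'}^2$, proposition 3.1 (i) and lemma 2.1 give $|B(s)|,|J(s)|\ge n^{-C}$. If $s>R_{k'}^2$, then $s$, $r_1s$ and $r_2s$ are opaque. In that case $|J(s)|\ge c$ and $|B(s)|\ge1/s$. So every term of (5.4) is at least $-C\log n$, and the negative terms add up to $o(s_n^\rho)$.

Fix $\varepsilon>0$. On $[R\min r_i,R]$ we have $\log|B(s)|\ge(L-\varepsilon)s^\rho$ outside a set $\mathcal X$ of logarithmic measure $o(1)$. We may take $\mathcal X$ to be a union of $O(R^\rho)$ intervals. Indeed, the threshold can be replaced by a step function, and $\log|B|$ is concave between consecutive zeros. It remains to prove
$$\sum_{w:\ r_ws_n\in\mathcal X}p_w=o(1).\tag{5.5}$$

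Let $I$ be an interval in this range, of logarithmic length $|I|<|\log r_1|$. Consider the words with $i$ letters 1 and $j$ letters 2 such that $r_ws_n\in I$. For each $j$ there is at most one such $i$. It exists only if $j\vartheta$ lies, modulo 1, in a given interval of length $C|I|$. Moreover $i+j\asymp n$, and the total weight of these words is
$$\binom{i+j}jp_1^ip_2^j\le Cn^{-1/2}e^{-c(j-j_n)^2/n}$$
for a suitable $j_n$. Apply (5.1) to blocks of length $\sqrt n$. The interval $I$ then carries weight at most $C|I|+Cn^{-1/4}$. Summing over the $O(\log^2n)$ intervals proves (5.5). $\diamondsuit$

For $\Gamma\in Sl_2(\mathbb R)$ of large norm, let $S(\Gamma)$ be the most contracted direction and $U(\Gamma)=S(\Gamma^{-1})$. A unit vector $v$ satisfies
$$|\Gamma v|\ge\|\Gamma\|\sin\angle(v,S(\Gamma)),\qquad\sin\angle(\Gamma v,U(\Gamma))\le\big(\|\Gamma\|\,|\Gamma v|\big)^{-1}.\tag{5.6}$$

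For $E>0$ put $s_n=r_1^{-n}E$. Let $\Gamma_n(E)$ be the propagator on $[0,\alpha^{-n}]$. It is the conjugate of $\Gamma(s_n)$ by $\mathrm{diag}(1,\alpha^n)$. The matrix $\Pi_n=\Gamma_n(E)\Gamma_{n-1}(E)^{-1}$ is the conjugate of $\Gamma_n(r_2E)$ by a fixed diagonal matrix.

We call $E$ *hyperbolic* if the following two conditions hold:

- $\log\|\Gamma_n(E)\|\sim Ls_n^\rho$;
- the slope $\varsigma_n$ of $U(\Gamma_n(E))$ satisfies $cn\le\big|\log|\varsigma_n|\big|\le Cn$ for large $n$.

In this case (5.3) and (5.6) give
$$\sin\angle\big(S(\Gamma_n),S(\Gamma_{n+1})\big)\le\frac{\|\Pi_{n+1}\|}{\|\Gamma_n\|\,\|\Gamma_{n+1}\|}\le e^{-(2L-o(1))s_n^\rho}.$$
So $S(\Gamma_n)$ converges at this rate to a direction $S$, as in Ruelle's argument [15]. For $v\ne0$,
$$\log|\Gamma_nv|\sim-Ls_n^\rho\ \text{ if }v\in S,\qquad\log|\Gamma_nv|\sim Ls_n^\rho\ \text{ otherwise.}\tag{5.7}$$

**Lemma 5.2** *If $r_2E$ is hyperbolic, then so is $E$.*

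Proof: We have $\log\|\Pi_n\|\sim Lp_2s_n^\rho$. The direction $S(\Pi_n)$ is within $e^{-cs_n^\rho}$ of a fixed direction. The slope of $U(\Pi_{n-1})$ is exponentially small or large, and no more. So, whatever the fixed direction is,
$$\angle\big(U(\Pi_{n-1}),S(\Pi_n)\big)\ge e^{-Cn},\qquad n\ge n_0 .$$
Take $n_0$ large, a unit vector $v_{n_0}\in U(\Pi_{n_0})$, and $v_n=\Pi_nv_{n-1}$. By (5.6) and induction, the direction of $v_n$ is within $e^{-cs_n^\rho}$ of $U(\Pi_n)$, and
$$\log|v_n|=\sum_{n_0<j\le n}\log\|\Pi_j\|+O(n^2)\sim\frac{p_2}{1-p_1}Ls_n^\rho=Ls_n^\rho .$$
The vector $v_n$ is the image of a fixed vector by $\Gamma_n(E)$. With (5.3), this gives the growth of $\|\Gamma_n(E)\|$. By (5.6), $U(\Gamma_n(E))$ is within $e^{-cs_n^\rho}$ of $U(\Pi_n)$, which gives the condition on the slope. $\diamondsuit$

**Proof of theorem 1.2.** Completeness is theorem 1.1 ii).

Let $f$ be an eigenfunction with eigenvalue $-E$. Then $E>0$, since constants are not in $L^2$. The energy $E$ is an atom of some $\sigma_{oo}$, so it satisfies the conclusions of proposition 3.1.

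We check that $r_2^{k_0}E$ is hyperbolic. The growth of the norm is given by lemma 5.1 and (5.3). By (5.6), $U(\Gamma_n)$ is within $e^{-cs_n^\rho}$ of the second column of $\Gamma_n$. This column has slope $\alpha^nQ_{22}(s_n)$. By opacity, its modulus lies between constant multiples of $s_n^{\theta_2-\theta_1-\delta}$ and $s_n^{\theta_2-\theta_1+\delta}$, and $|\theta_2-\theta_1|\ge24\delta$.

By lemma 5.2, applied $k_0$ times, $E$ is hyperbolic. On $[0,\alpha^{-n}]$ both $f$ and $f'(x)=f'(0)-E\int_0^xf\,dm_{\langle\infty\rangle}$ are $O(e^{Cn})$. So $f$ is the decaying solution in (5.7). Since $s_n^\rho=E^\rho\tau(\alpha^{-n})$, the theorem holds along the points $\alpha^{-n}$.

Any interval $[x,y]\subset[0,\alpha^{-n}]$ is a union of $O(n)$ cells and of at most two pieces of cells of bounded scale. All these cells have length $e^{O(n)}$. A cell of scale $s$ has $\tau$-length $(s/E)^\rho$. By (5.3), the propagator on $[x,y]$ and its inverse have norm at most
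$$\exp\big(LE^\rho(\tau(y)-\tau(x))+o(s_n^\rho)\big).$$
Let $\alpha^{-n+1}\le x\le\alpha^{-n}$. Propagating backwards from $\alpha^{-n}$ gives the upper bound on $|f(x)|+|f'(x)|$. Propagating from 0 gives the lower bound. $\diamondsuit$

**Remark 5.1:** The rate $L|\lambda|^\rho$ is the Lyapounov exponent that the Thouless formula (cf [13]) associates with the integrated density of states $c_0|\lambda|^\rho$.

## References

[1] A. AVILA, *Density of positive Lyapunov exponents for SL(2,R)-cocycles*, J. Amer. Math. Soc. 24 (2011), 999-1014.

[2] E. BEDFORD, R. GRIGORCHUK, N.-B. DANG and M. LYUBICH, *Spectrum of the basilica group and the associated real and complex 2D dynamics*, arXiv:2610.31961.

[3] J. BOURGAIN and M. GOLDSTEIN, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000), 835-879.

[4] L. HÖRMANDER, The Analysis of Linear Partial Differential Operators I, Springer, 1983.

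[5] T. KATO, Perturbation Theory for Linear Operators, Springer, 1966.

[6] J. KIGAMI, Analysis on Fractals, Cambridge Univ. Press, 2001.

[7] J. KIGAMI and M. L. LAPIDUS, *Weyl's problem for the spectral distribution of Laplacians on p.c.f. self-similar fractals*, Commun. Math. Phys. 158 (1993), 93-125.

[8] L. KUIPERS and H. NIEDERREITER, Uniform Distribution of Sequences, Wiley, 1974.

[9] N. LAL and M. L. LAPIDUS, *Hyperfunctions and spectral zeta functions of Laplacians on self-similar fractals*, arXiv:1202.4126.

[10] Y. LAST and B. SIMON, *The essential spectrum of Schrödinger, Jacobi, and CMV operators*, J. Anal. Math. 98 (2006), 183-220.

[11] B. Ya. LEVIN, Distribution of Zeros of Entire Functions, Amer. Math. Soc., 1980.

[12] T. LINDSTRØM, Brownian motion on nested fractals, Mem. Amer. Math. Soc. 420, 1990.

[13] L. PASTUR and A. FIGOTIN, Spectra of Random and Almost-Periodic Operators, Springer, 1992.

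[14] S. MOLCHANOV and L. ZHENG, *Cluster expansion of the resolvent for the Schrödinger operator on non-percolating graphs with applications to Simon-Spencer type theorems and localization*, J. Spectr. Theory 7 (2017), 733-770.

[15] D. RUELLE, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979), 27-58.

[16] C. SABOT, *Pure point spectrum for the Laplacian on unbounded nested fractals*, J. Funct. Anal. 173 (2000), 497-524.

[17] C. SABOT, Spectral properties of self-similar lattices and iteration of rational maps, Mémoires de la SMF 92 (2003), arXiv:math-ph/0201040.

[18] C. SABOT, *Spectral analysis of a self-similar Sturm-Liouville operator*, arXiv:math-ph/0401056.

[19] L. SHOU, W. WANG and S. ZHANG, *Edge localization and Lifshitz tails for graphs with Ahlfors regular volume growth*, arXiv:2604.01584.

[20] B. SIMON and T. SPENCER, *Trace class perturbations and the absence of absolutely continuous spectra*, Commun. Math. Phys. 125 (1989), 113-125.

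[21] M. SOLOMYAK and E. VERBITSKY, *On a spectral problem related to self-similar measures*, Bull. London Math. Soc. 27 (1995), 242-248.

[22] A. TEPLYAEV, *Spectral analysis on infinite Sierpiński gaskets*, J. Funct. Anal. 159 (1998), 537-567.
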